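\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,slashed}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newcommand{\R}{\mathbb R}\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\Sph}{\mathbb S}\newcommand{\slg}{\slashed g}
\newcommand{\pa}{\partial}\newcommand{\eps}{\epsilon}
\newcommand{\wt}{\widetilde}\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}\newcommand{\cR}{\mathcal R}
\newcommand{\Ric}{\operatorname{Ric}}\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title{Final states of vacuum perturbations of the Nariai spacetime}
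\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, without symmetry assumptions, the fate of every observer in every small vacuum perturbation of the Nariai spacetime, the unstable solution at which the two horizons of a Schwarzschild--de~Sitter black hole merge. Each inextendible causal curve reaches a smooth de~Sitter-like conformal boundary, or enters a region of bounded lifetime, or stays in a region where the metric converges exponentially to a Kerr--de~Sitter metric or an extremal limit of one. If the length of the spatial circle is not a multiple of $2\pi$, then for open and dense data there are finitely many regions of the last kind, all subextremal. Arbitrarily small perturbations can produce arbitrarily many black holes. We also find the sharp rate at which the basin of attraction of a slowly rotating Kerr--de~Sitter black hole shrinks as its mass tends to the maximal value.
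\end{abstract}
\maketitle

\section{Introduction}

We study the Einstein vacuum equations with positive cosmological constant,
\begin{equation}\label{EqEin}
\Ric(g)=\Lambda g,
\end{equation}
in signature $(-,+,+,+)$ and in units with $\Lambda=1$. An initial data set $D=(\mathsf h,\mathsf k)$ will always be a smooth solution of the constraint equations. It has a unique maximal globally hyperbolic development $(M,g)$ \cite{CBG}. Weak cosmic censorship, the cosmic no-hair conjecture and the final state conjecture together predict the generic future of $(M,g)$. An observer who avoids falling into a black hole should either see de~Sitter space, or remain outside one of finitely many Kerr--de~Sitter (KdS) black holes.

Without symmetry, this is known near stable solutions: de~Sitter space \cite{Fr}, slowly rotating KdS black holes \cite{HV18}, and their charged analogues \cite{H18}. The black hole theorems require non-degenerate horizons. As pointed out in \cite[\S1.1.1]{H18}, the permitted perturbations shrink to zero at the boundary of the non-degenerate parameter range, and the method fails on that boundary. For a black hole without charge or rotation, the boundary is the maximal mass $M_\bullet=1/3$. There the exterior region degenerates to the \emph{Nariai spacetime} \cite{Na},
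\begin{equation}\label{EqNariai}
-d\tau^2+\cosh^2\tau\,d\theta^2+\slg\quad\text{on }\R_\tau\times\Sigma,\qquad \Sigma=(\R/\ell\Z)_\theta\times\Sph^2,
\end{equation}
where $\slg$ is the unit round metric and $\ell>0$. This solution is unstable, so the question is what it decays into. We answer this for all nearby data.

\subsection{Statement of the main result}

In \S\ref{SecKdS} we write the KdS metrics of nearly maximal mass as a smooth family $g_b$ of stationary metrics, with $b=(E,J)\in\R\times\R^3$ small, on
\[
\Omega=[0,\infty)_t\times[-4,4]_x\times\Sph^2 .
\]
Here $J$ is the angular momentum per unit mass, and $E^2$ is comparable to $M_{\max}(J)-M_\bullet$. For $E\ne0$ the black hole is subextremal, with horizons near $x=\pm1$. For $E=0$, $g_b$ is the extremal limit known as the rotating Nariai metric \cite{BM}.

Fix $k\in\N$. An \emph{exterior region} with parameters $b$ is an embedding $F\colon\Omega\to M$ such that $F^*g-g_b$ decays exponentially in $t$, together with $k$ derivatives. It is \emph{subextremal} if $E\neq0$. Let $D_N$ be the data of \eqref{EqNariai} at $\tau=0$, and let $\|\cdot\|_s$ be the $H^s\times H^{s-1}$ norm on data.

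\begin{thm}\label{ThmMain}
Given $\ell$ and $k$, there exist $s_0\in\N$ and $\eps_0,\beta,C>0$ such that the following holds. Let $D$ be initial data on $\Sigma$ with $\|D-D_N\|_{s_0}\le\eps\le\eps_0$. Then the future inextendible causal curves $\gamma$ starting on $\Sigma$ fall into three disjoint classes.
\begin{itemize}
\item[$(+)$] $\gamma$ ends on a smooth spacelike conformal boundary. If $\gamma$ is a geodesic, it is future complete.
\item[$(-)$] $\gamma$ enters a closed set $\cC=J^+(\cC)$, which is independent of $\gamma$ and is not met by the curves of the other classes. The boundary of $\cC$ is a smooth spacelike hypersurface, and all timelike curves in $\cC$ have length at most $3$.
\item[$(0)$] $\gamma$ eventually stays in an exterior region $F$ with $|b|\le C\eps$ and
\begin{equation}\label{EqDecay}
|\pa^{j}(F^*g-g_b)|\le C\eps^\beta e^{-\beta t},\qquad |j|\le k.
\end{equation}
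If $E\ne0$, then for some $t_*$ all curves meeting $F(\{t\ge t_*,\ x=\pm\frac32\})$ have class $\pm\sgn E$.
\end{itemize}
\end{thm}

Thus a subextremal exterior region has a black hole on one side and an expanding region on the other. The collapsing region $\cC$ is invisible to all observers who do not enter it. Extremal limits must be allowed in class $(0)$, since $D_N$ itself is covered by the theorem. They are exceptional:

\begin{thm}\label{ThmGeneric}
Let $\ell\notin2\pi\Z$, and let $\eps_0$ be small enough. Among the data with $\|D-D_N\|_{s_0}<\eps_0$, there is a subset, open and dense in the $C^\infty$ topology, for which the development contains finitely many subextremal exterior regions (possibly none) such that every curve of class $(0)$ eventually stays in one of them.
\end{thm}

This proves the conjectured picture in a full neighborhood of an unstable solution. The number of black holes in the final state is not bounded:

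\begin{thm}\label{ThmMany}
For all $\ell>0$ and $N\in\N$, every $C^\infty$ neighborhood of $D_N$ contains a non-empty open set of data whose developments contain $N$ pairwise disjoint subextremal exterior regions.
\end{thm}

We do not describe the singularity inside $\cC$, and we do not treat charged black holes. The restriction on $\ell$ in Theorem~\ref{ThmGeneric} is used only to deform solutions of the constraint equations.

\subsection{Results for nearly extremal Kerr--de~Sitter black holes}

Let $D(b)$ be the data of $g_b$ on $\{t=0,\ |x|\le9\}$.

\begin{thm}\label{ThmUniform}
There is $c_*>0$ such that if $|b|\le c_*$ and $0<\|D-D(b)\|_{s_0}=\eps\le c_*|E|$, then the development of $D$ contains a subextremal exterior region satisfying \eqref{EqDecay}, with parameters within $C\eps$ of $b$. All constants are independent of $b$.
\end{thm}

The basin of attraction therefore has radius at least a constant times $(M_{\max}-M_\bullet)^{1/2}$. This is sharp up to the constant, see \S\ref{SubsecSign}. In particular, Theorem~\ref{ThmMain} cannot be deduced from the stability of the individual black holes: the perturbation is in general not small compared with the value of $E$ that it produces.

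\subsection{Further related work}

The instability of \eqref{EqNariai} was studied by Ginsparg--Perry \cite{GP}. Bousso \cite{Bo} argued, using a spherically symmetric semiclassical model, that it breaks the universe into de~Sitter regions separated by black holes. Theorems~\ref{ThmMain}--\ref{ThmMany} establish this scenario for the classical vacuum equations, where it is driven by gravitational waves. Beyer \cite{Be} treated homogeneous perturbations. Perturbations with Gowdy or $U(1)$ symmetry were studied numerically in \cite{Be,BEF}. We know of no earlier non-linear result on the final state without symmetry.

For subextremal KdS black holes, see also Fang \cite{Fa} and the conditional theorem of Hintz--Petersen--Vasy \cite{HPV}; for their expanding regions, see \cite{FS,HV24}. The corresponding theorem for $\Lambda=0$ is \cite{H26}. The other kind of degeneracy, where the event and Cauchy horizons merge, was studied in spherical symmetry in \cite{AKU}. Static solutions with several black holes exist for $\Lambda>0$ \cite{DGSW,LR,Mc}, so stationarity alone does not identify a final state.

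\subsection{Strategy of the proof}

Modulo gauge, the linearized equations on the region seen by one Nariai observer have five non-decaying solutions. Four are stationary and correspond to $b$. The fifth grows like $e^t$ and changes the area of the spheres. We realize all five by an explicit family $g_p$ of exact solutions, $p=(a,b)$. For $E\neq0$ the growing solution is pure gauge, with a gauge vector field of size $1/E$. Treating it as physical gives a linear estimate which is uniform in $b$ (Theorem~\ref{ThmLin}). As in \cite{HV18,H18}, only finitely many gauge modes need to be removed. In place of constraint damping we use that exactness of a finite-dimensional complex is an open condition.

We then follow a given causal curve. Suppose the data near it are $\eps$-close to those of $g_p$. Either the growing mode reaches a fixed size within a time proportional to $\log(1/\eps)$, and the solution expands or collapses, or we find a later slice on which the error is $\eps^{1+\kappa}$. The growth of the time steps absorbs the loss of derivatives caused by trapping. Iterations over time slabs are used for quasilinear waves on black holes in \cite{DHRT,Ma}, and the superlinear convergence is modeled on the Nash--Moser scheme. Genericity follows by counting the branches of this iteration.

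Beyond standard local theory, we use two results as black boxes: the microlocal theory of resonances (\S\ref{SubsecRes}) and Friedrich's stability theorem for conformal boundaries (Lemma~\ref{LemmaExit}).

\subsection{Notation}

Tensors are measured in $t$-independent frames. We write $\|u(t)\|_j$ for the sum of the $L^2$ norms, on the slice at time $t$, of all spacetime derivatives of $u$ of order $\le j$. Further, $\delta^*\xi=\nabla_{(\mu}\xi_{\nu)}$ and $\Box=\nabla^\mu\nabla_\mu$. Finally
\[
\cK=\tfrac3{16}W_{\alpha\beta\mu\nu}W^{\alpha\beta\mu\nu},
\]
where $W$ is the Weyl tensor. Thus $\cK=1$ for \eqref{EqNariai}, and $\cK=9M_\bullet^2/r^6$ for Schwarzschild--de~Sitter.

\section{Kerr--de~Sitter black holes near the Nariai limit}\label{SecKdS}

Put $e^t=\sinh\tau+\cosh\tau\cos\theta$, $x=\cosh\tau\sin\theta$ and $y=e^{-t}x$. Then
\begin{equation}\label{EqCoord}
\cosh\tau\cos\theta-\sinh\tau=e^{-t}(1-x^2),
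\end{equation}
and \eqref{EqNariai} becomes
\[
g_0=q+\slg,\qquad q=-dt^2+e^{2t}dy^2=-dt^2+(dx-x\,dt)^2 .
\]
Translations of $t$ at fixed $x$, and of $y$ at fixed $t$, are isometries. The vector field $\pa_t$ is always taken at fixed $x$. For a symmetric 2-tensor $u$, let $\Phi(u)$ be the average over $\Sph^2$ of $\frac12\tr_{\slg}(u|_{T\Sph^2})$. This is a function of $(t,x)$, and $\Phi(\delta^*\xi)=0$ on $g_0$.

\begin{prop}\label{PropFamily}
For $p=(a,b)=(a,E,J)\in\R^5$ with $b$ small, there are solutions $g_p$ of \eqref{EqEin}, defined where $z:=Ex+ae^t$ is small, with the following properties.
\begin{enumerate}
\item The components of $g_p$ with respect to $dt$, $dx-x\,dt$ and $T^*\Sph^2$ are smooth functions of $(z,\omega,b)$, $\omega\in\Sph^2$. For $p=0$ we get $g_0$. Translating $t$ by $T$ replaces $a$ by $ae^T$, and translating $y$ by $y_1$ replaces $a$ by $a+Ey_1$.
\item $g_b:=g_{(0,b)}$ is stationary and has two null hypersurfaces $x=\pm1+\cO(|b|)$. For $E\ne0$ it is a subextremal KdS metric with these horizons, and $M_{\max}(J)-M_\bullet$ is comparable to $E^2$.
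\item Let $g_b'(p')$ be the derivative of $g_p$ at $(0,b)$ in the direction $p'$. Then $g_0'(a',E',0)$ is spherically symmetric with $\Phi=2(a'e^t+E'x)$, and $g_0'(0,0,J')=-4e^t\,dy\cdot(J'\times\omega)^\flat$.
\item For $b=0$ and $a\ne0$, with $r=1+z+\cO(z^2)$,
\begin{equation}\label{EqKS}
g_p=-\frac{dr^2}{f}+\frac{f}{a^2}\,dy^2+r^2\slg,\qquad f=\frac{(r-1)^2(r+2)}{3r}.
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
Let $Z=J\times\omega$, $w=J\cdot\omega$, $\Xi=1+|J|^2/3$, $\Theta=1+w^2/3$, $\rho^2=r^2+w^2$ and $\Delta=(r^2+|J|^2)(1-r^2/3)-2M_\bullet r$. In Boyer--Lindquist coordinates $(t_0,r,\omega)$, the dual KdS metric $G$ (see \cite[\S3.2]{H18}) is
\begin{gather*}
\rho^2G=\Delta\pa_r^2-\Delta^{-1}U^2+\mathcal A(\pa_{t_0}),\qquad U=\Xi\bigl((r^2+|J|^2)\pa_{t_0}+Z\bigr),\\
\mathcal A(V)=\frac{\Xi^2}{\Theta}\bigl(\slg^{-1}+2V\cdot Z+|Z|^2V^2\bigr)-\frac{\Theta+\Xi}{3\Theta}(\slashed\nabla w)^2 .
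\end{gather*}
Define $(r_*,M_\bullet)$ near $(1,\frac13)$ by $\Delta'(r_*)=0$ and $\Delta(r_*)=E^2$. By the implicit function theorem these are smooth in $(E^2,|J|^2)$, and $\pa M_\bullet/\pa(E^2)=-1/(2r_*)$. Write $E^2-\Delta=v(r)^2$ with $v$ smooth and $v'(r_*)>0$.

Let $E\neq0$. Shift $t_0$ and the azimuth around $J$ by functions of $r$, so that $\pa_r$ is replaced by $\pa_r-vU/(E\Delta)$. The first two terms of $\rho^2G$ become $E^2\pa_r^2-(U/E+v\pa_r)^2$, which is analytic across $\Delta=0$. Put $t=Et_0/c_0$ and $n=\Xi(r^2+|J|^2)/c_0$, with $c_0$ chosen so that $n(r_*)=v'(r_*)$. There is a unique smooth coordinate $z(r)$ with $(v/n)\pa_r=z\pa_z$ and $z'(r_*)=1$. Writing $\Xi/n=H_0+zH(z)$, we get
\[
U/E+v\pa_r=n\bigl(\pa_t+z\pa_z+E^{-1}(H_0+zH)Z\bigr).
\]
Subtracting $E^{-1}|J|(H_0t+\int_0^zH)$ from the azimuth removes the last term. Finally substitute $z=Ex+ae^t$. The result is
\begin{equation}\label{EqFamily}
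\rho^2G_p=-n^2(\pa_t+x\pa_x)^2+(z')^2(\pa_x-HZ)^2+\mathcal A\Bigl(\frac{E(\pa_t+x\pa_x)-z\pa_x-H_0Z}{c_0}\Bigr).
\end{equation}
This is smooth at $E=0$, and solves \eqref{EqEin} there by continuity. At $p=0$ we have $n=z'=\rho=1$ and $H=-2$, which gives (1) and (3). For $a=0$ we have $\rho^2G(dx,dx)=(z')^2-n^2x^2=(z')^2\Delta/E^2$, which gives (2). For $b=0$ we have $v^2=r^2f$, $n=r^2$ and $z'=nz/v$, which gives (4).
\end{proof}

We write $D(p)$ for the data of $g_p$ at $t=0$.

\section{The gauge-fixed equations}\label{SecGauge}

Given a solution $\bar g$ of \eqref{EqEin}, we solve for $g=\bar g+\wt g$ in the wave map gauge:
\begin{equation}\label{EqRed}
\Ric(g)-g-\delta_g^*\Upsilon=0,\qquad \Upsilon_\mu=g_{\mu\lambda}g^{\alpha\beta}\bigl(\Gamma(g)-\Gamma(\bar g)\bigr)^\lambda_{\alpha\beta}.
\end{equation}
To data $D$ near those of $\bar g$ we assign Cauchy data for $\wt g$ by taking the lapse and shift of $\bar g$, and determining their time derivatives from $\Upsilon=0$. This map is smooth and loses no derivatives. The constraints then imply $\Upsilon\equiv0$. At $\bar g=g_b$, the linearizations of $\Upsilon$ and of $-2$ times \eqref{EqRed} are
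\[
B_bu=\operatorname{div}u-\tfrac12d\tr u,\qquad (L_bu)_{\mu\nu}=\Box u_{\mu\nu}+2R_{\mu\alpha\nu\beta}u^{\alpha\beta}.
\]
With $P_b=\Box+1$ on 1-forms, we have
\begin{equation}\label{EqComm}
2B_b\delta^*=P_b,\qquad L_b\delta^*=\delta^*P_b,\qquad B_bL_b=P_bB_b .
\end{equation}

We work on the tube $\cT=\{t\ge0,\ |x|\le\min(5+t,10)\}$. For metrics close to $g_0$, causal curves satisfy
\begin{equation}\label{EqSpeed}
|dy/dt|\le1.1\,e^{-t}.
\end{equation}
So the lateral boundary of $\cT$ is spacelike, and past-directed causal curves stay in $\cT$ until they reach $t=0$.

\begin{lemma}\label{LemmaEnergy}
There is $A\ge2$ such that for every $s\geq5$ there are $\eta_1,C>0$ with the following property. Let $\|\bar g-g_0\|_{C^{s+2}}\le\eta_1$, and let $\wt g$ solve \eqref{EqRed} for $t_0\le t\le t_1$, on $\cT$ or on $\{|x|\le9\}$, with $\|\wt g(t)\|_5\le\eta_1$. Then
\begin{equation}\label{EqEnergy}
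\|\wt g(t)\|_j\le Ce^{A(t-t_0)}\|\wt g(t_0)\|_j,\qquad 5\le j\le s.
\end{equation}
If $\bar g$ and $\wt g$ depend on a parameter $\sigma$, and $\varrho$ bounds $\|\pa_\sigma\wt g(t)\|_5+\|\pa_\sigma\bar g\|_{C^{s+2}}$, then
\begin{equation}\label{EqEnergyDer}
\|\pa_\sigma\wt g(t)\|_j\le Ce^{A(t-t_0)}\bigl(\|\pa_\sigma\wt g(t_0)\|_j+\varrho\|\wt g(t_0)\|_{j+1}\bigr),\qquad 5\le j\le s-1.
\end{equation}
For $|b|\le\eta_1$, the propagators of $L_b$ and $P_b$ grow at most like $Ce^{(A-1)t}$ in the norms of order $\le s+6$.
\end{lemma}

\begin{proof}
The point is that $A$ does not depend on $s$. Write the equation as $g^{\mu\nu}\nabla_\mu\nabla_\nu\wt g+2R\cdot\wt g=\mathcal N$, using the connection and curvature of $g_0$. Here $\mathcal N$ depends on $(\wt g,\nabla\wt g)$, vanishes for $\wt g=0$, and has no linear part when $\bar g=g_0$. The basic energy estimate for the left hand side has a fixed growth rate $A_0$, and the lateral flux has the good sign.

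Commute with the rotations and with $Y=e^t\pa_x$, which are Killing fields of $g_0$. Since $\pa_x^i=e^{-it}Y^i$, passing from $Y$ to $\pa_x$ only lowers the growth rate. Every remaining term contains $g-g_0$, $\bar g-g_0$ or one of their derivatives as an extra factor. By the Moser inequalities it is at most $C_s\eta_1\|\wt g\|_j$. Higher time derivatives are recovered from the equation. Take $C_s\eta_1\le1$ and $A=A_0+2$.

The same argument treats $L_b$, $P_b$ and the equation for $\pa_\sigma\wt g$. In the latter, the additional terms are bounded by $C\varrho\|\wt g\|_{j+1}$, and Duhamel's formula gives \eqref{EqEnergyDer}.
\end{proof}

By continuation, the solution exists as long as the right hand side of \eqref{EqEnergy} for $j=5$ stays below $\eta_1$, however large the higher norms are.

We will also use the following consequence of \cite{CBG}. If $S\subset M$ is a compact acausal spacelike hypersurface with boundary, then any development of its data embeds isometrically in $M$. Indeed, $S$ is contained in a spacelike Cauchy hypersurface \cite{BS}.

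\section{Linear analysis}\label{SecLin}

\subsection{Resonance expansions}\label{SubsecRes}

Let $X=[-10,10]\times\Sph^2$, and let $Q_b$ be $L_b$ or $P_b$. A \emph{generalized mode} of rate $\lambda\in\C$ is a finite sum $e^{\lambda t}\sum t^ju_j$ with smooth stationary $u_j$.

\begin{thm}\label{ThmRes}
There is $\beta_0\in(0,1)$ such that for each large $m$ there is $d\in\N$ with the following properties for small $b$.
\begin{enumerate}
\item The generalized mode solutions of $Q_bu=0$ on $\R\times X$ with $\Re\lambda>-\beta_0$ span a finite-dimensional space $\cR(Q_b)$. It has a basis which is continuous in $b$ in the $C^\infty$ topology. For $b=0$, only rates with $\Re\lambda\ge0$ occur.
\item For every smooth solution of $Q_bu=0$ on $[5,\infty)\times X$ there is a unique $\Pi_bu\in\cR(Q_b)$ with
\[
|\Pi_bu|+e^{\beta_0t}\|(u-\Pi_bu)(t)\|_m\le C\|u(5)\|_{m+d}.
\]
It depends continuously on $b$ and on the Cauchy data of $u$, and $C$ is independent of $b$.
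\end{enumerate}
\end{thm}

\begin{proof}
We apply the theory of Vasy \cite{Va}, with Dyatlov's estimate at normally hyperbolic trapping \cite[Theorem~1 and Remark~(i)]{Dy}, in the form developed in \cite[\S5]{HV16}, \cite{H17} and \cite[\S5.1]{HV18}. It concerns stationary principally scalar wave operators on a domain with spacelike lateral boundary, and it uses the following hypotheses.
\begin{itemize}
\item[(i)] The conormal bundles of the horizons are radial sets with the red-shift sign.
\item[(ii)] In the past, every null geodesic tends to a radial set or to the trapped set. In the future, every null geodesic off the radial sets leaves the domain or tends to the trapped set.
\item[(iii)] The trapped set is symplectic of codimension $2$, and $r$-normally hyperbolic for every $r$.
\item[(iv)] At the trapped set, the subprincipal operator is symmetric, up to a sufficiently small error, for a positive definite inner product.
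\end{itemize}
The conclusion is that, on Sobolev spaces of high order, $e^{-\lambda t}Q e^{\lambda t}$ has a meromorphic inverse in a half plane $\Re\lambda\ge-\beta_1$, $\beta_1>0$, with finitely many poles and polynomial bounds for large $|\lambda|$. The bounds are uniform under small stationary perturbations in which the horizons persist. The inverse, and the space of resonant states in an open set with no pole on its boundary, depend continuously on the perturbation. See \cite[Theorem~5.4, \S5.1.2, Proposition~5.11]{HV18}; these are formulated for KdS, but their proofs use only the hypotheses above.

We verify the hypotheses for $g_0$. Along a null geodesic, the momentum dual to $y$ and the angular momentum are conserved. Hence $v=e^t\,dy/dt\in[-1,1]$ satisfies
\[
\frac{dx}{dt}=x+v,\qquad\frac{dv}{dt}=-v(1-v^2).
\]
The fixed points $(x,v)=(\mp1,\pm1)$ are the horizon generators. They are sources, with rates $1$ and $2$. The only other fixed point is the saddle $(0,0)$, with rates $\pm1$. This gives (i) and (ii). The trapped set is where $x$ and its dual variable vanish. On it, the flow is the periodic geodesic flow of $\Sph^2$, which gives (iii). The subprincipal operator of $Q_0$ is parallel transport along null geodesics \cite{H17}. This preserves the positive definite metric $g_0+2dt^2$ along $x=0$, which gives (iv). The horizons persist by Proposition~\ref{PropFamily}(2).

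Choose $\beta_0<\min(1,\beta_1/2)$ so that $L_0$ and $P_0$ have no poles in $-2\beta_0\le\Re\lambda<0$. Cut $u$ off near $t=5$, take the Laplace transform, and shift the contour to $\Re\lambda=-\beta_0$. This proves the theorem.
\end{proof}

By uniqueness and \eqref{EqComm}, $\Pi_b$ commutes with $\delta^*$ and $B_b$.

\subsection{Modes of the Nariai spacetime}

\begin{prop}\label{PropModes}
If $u\in\cR(L_0)$ and $B_0u=0$, then $u=g_0'(p')+\delta^*\xi$ for some $p'\in\C^5$ and a smooth 1-form $\xi$.
\end{prop}

\begin{proof}
The Lie derivative along $Y=e^t\pa_x$ preserves $\cR(L_0)$ and raises rates by $1$, so it is nilpotent. Thus $u$ is polynomial in $x$. Call a finite sum of terms $e^{\lambda t}t^jx^i$ with $\Re\lambda\ge0$ \emph{non-decaying}. A non-decaying solution of
\begin{equation}\label{EqKG}
(\Box_q-\mu)\phi=0,\qquad\mu>0,
\end{equation}
vanishes. Indeed, its leading coefficient as a polynomial in $y$ solves $\ddot c+\dot c+\mu c=0$, so it decays.

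The tensor $u$ solves the linearized Einstein equation. Since $\cR(L_0)$ is finite-dimensional, $u$ contains finitely many spherical harmonics, which we treat separately as in \cite{KI,H18}. Let $\mathsf Y$ be a spherical harmonic of degree $l$, and put $L=l(l+1)$.

\emph{Even parity.} For $l\ge1$, a gauge transformation given by differential operators applied to $u$ brings it to the form $u=H\mathsf Y+\phi\mathsf Y\slg$, with $H$ a symmetric 2-tensor in $(t,x)$. For $l=0$ it already has this form. The spherical and $(t,x)$ components of the equation are
\begin{gather}
(\tr_qH)\slashed\nabla^2\mathsf Y+(\Box_q\phi-(L-2)\phi)\mathsf Y\slg=0,\label{EqEven1}\\
\tfrac12\dot R\,q+\tfrac12LH=\nabla^2\phi,\label{EqEven2}
\end{gather}
where $\dot R$ is the variation of the scalar curvature of $q$ in the direction $H$.

For $l\ge2$, \eqref{EqEven1} gives $\tr_qH=0$ and \eqref{EqKG} with $\mu=L-2$. So $\phi=0$, and the trace-free part of \eqref{EqEven2} gives $H=0$. For $l=1$ we have $\slashed\nabla^2\mathsf Y=-\mathsf Y\slg$, so the gauge can be chosen with $\phi=0$, and again $H=0$.

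For $l=0$, the equations give $\nabla^2\phi=-\phi q$ and $\dot R=-2\phi$. Hence
\begin{equation}\label{EqDilaton}
\phi\in\operatorname{span}\{e^t,\ x,\ e^{-t}(1-x^2)\}.
\end{equation}
The last solution decays, so subtracting some $g_0'(a',E',0)$ gives $\phi=0$. Then $H$ is a first order deformation of a constant curvature metric which preserves the curvature. On a simply connected domain it is a Lie derivative.

\emph{Odd parity.} After a gauge transformation, $u=2\mathsf A\cdot\slashed{\star}d\mathsf Y$ for a 1-form $\mathsf A$ in $(t,x)$. The equation is $\nabla^b(d\mathsf A)_{ba}=(L-2)\mathsf A_a$. For $l\ge2$, the function $\star_qd\mathsf A$ solves \eqref{EqKG}, so it vanishes, and then $\mathsf A=0$. For $l=1$ it is constant, and we remove it by subtracting some $g_0'(0,0,J')$. Then $\mathsf A$ is exact, and $u$ is pure gauge because $\slashed{\star}d\mathsf Y$ is Killing.
\end{proof}

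\subsection{An estimate uniform in \texorpdfstring{$b$}{b}}

\begin{thm}\label{ThmLin}
Fix $m,d$ as in Theorem~\ref{ThmRes}, and $s\ge m$. For small $b$ there are linear maps $u\mapsto p'\in\R^5$ and $u\mapsto\xi$, defined on real smooth solutions of $L_bu=0$ on $\cT$, such that for $t\ge5$
\begin{gather}
|p'|+e^{-At}\|\xi(t)\|_{C^{s+4}}\le C\|u(0)\|_{m+d},\label{EqLin1}\\
\|(u-g_b'(p')-\delta^*\xi)(t)\|_m\le Ce^{-\beta_0t}\|u(0)\|_{m+d}+Ce^{At}\|B_bu(5)\|_{m+d}.\label{EqLin2}
\end{gather}
The map from the Cauchy data to $p'$ is continuous in $b$. If $b=0$, $B_0u=0$ and $\Phi(u)=2(a_0e^t+E_0x)+\cO(e^{-t})$, then $(a',E')=(a_0,E_0)$.
\end{thm}

\begin{proof}
Let $\zeta$ solve $P_b\zeta=-2B_bg_b'(p')$ with zero data at $t=5$, and put $w_b(p')=g_b'(p')+\delta^*\zeta$. Then $B_bw_b=0$ and $L_bw_b=0$. Consider
\[
\cR(P_b)\oplus\C^5\xrightarrow{\ \Psi_b\ }\cR(L_b)\xrightarrow{\ B_b\ }\cR(P_b),\qquad\Psi_b(\xi_0,p')=\delta^*\xi_0+\Pi_bw_b(p').
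\]
This is a complex of finite-dimensional spaces, continuous in $b$.

It is exact in the middle for $b=0$. Indeed, if $B_0v=0$, then Proposition~\ref{PropModes} gives $v=w_0(p')+\delta^*\xi_1$. Here $P_0\xi_1=0$ by \eqref{EqComm}, so $v=\Pi_0v=\Psi_0(\Pi_0\xi_1,p')$. Therefore $N_b=\Psi_b\Psi_b^*+B_b^*B_b$ is invertible for $b=0$, and uniformly so for small $b$. It commutes with $B_b^*B_b$, so
\[
v=\Psi_b(\Psi_b^*N_b^{-1}v)+N_b^{-1}B_b^*B_bv .
\]
Apply this to $v=\Pi_bu$. Put $(\xi_0,p')=\Psi_b^*N_b^{-1}v$ and $\xi=\xi_0+\zeta$. The last term above has size at most $C|\Pi_bB_bu|\le C\|B_bu(5)\|_{m+d}$. Theorem~\ref{ThmRes}, applied to $u$ and to $w_b(p')$, and Lemma~\ref{LemmaEnergy} now give \eqref{EqLin1}--\eqref{EqLin2}. We may take real parts. The final claim follows by applying $\Phi$ in \eqref{EqLin2} and letting $t\to\infty$.
\end{proof}

\section{The non-linear iteration}\label{SecIter}

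Fix $m\ge k+10$, large enough for Theorem~\ref{ThmRes} and for Lemma~\ref{LemmaExit} below. Put
\begin{equation}\label{EqConst}
m'=m+d+3,\qquad c=\frac1{4A(2A+\beta_0)},\qquad\kappa=\frac{c\beta_0}2,\qquad K=\frac{4A}{\beta_0}.
\end{equation}
Then $c\le1/(16A)$. Choose $s$ so large that, by interpolation, for small $\eps$
\begin{equation}\label{EqInterp}
\|\cdot\|_m\le\eps,\quad\|\cdot\|_{s-1}\le\eps^{-K}\quad\Longrightarrow\quad\|\cdot\|_{m'+1}\le\eps^{1-\kappa/2}.
\end{equation}
Next choose $\eta\in(0,1)$ so small that, for $|b|,|a|e^t\le3\eta$, Lemma~\ref{LemmaEnergy} and \eqref{EqSpeed} apply to $g_p$ on $\cT$ with room to spare, and $|\cK-1|\le\frac18$. Finally choose $\delta_0\ll\eta$ and then $\eps_1\ll\delta_0$.

\begin{definition}
A \emph{slab} is an acausal spacelike embedding $S$ of $[-9,9]\times\Sph^2$ into $M$, with data $D$. The triple $(S,p,\eps)$ is \emph{admissible} if $|p|\le\delta_0$, $0<\eps\le\eps_1$,
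\[
\|D-D(p)\|_m\le\eps,\qquad\|D-D(p)\|_s\le\eps^{-K},
\]
and $|\cK-1|\le\frac12$ between $S$ and the initial hypersurface, that is, on $J^-(S)\cap J^+(\Sigma)$. A curve \emph{crosses} $S$ if it meets it in $|x|\le2$.
\end{definition}

\subsection{Following a causal curve}

Let $(S,p,\eps)$ be admissible, and let $\gamma$ cross $S$. Put $T_1=\frac1{4A}\log\frac1\eps$. For $|y_1|\le4$, let $\cT(y_1)$ be the translate of $\cT$ by $y_1$ in $y$, and let
\[
\mathsf t(y_1)=\min\bigl(T_1,\ \log(\eta/|a+Ey_1|)\bigr)\ge5 .
\]
By Lemma~\ref{LemmaEnergy}, the solution of \eqref{EqRed} with $\bar g=g_p$ exists on $\cT(y_1)\cap\{t\le\mathsf t(y_1)+1\}$, with
\begin{equation}\label{EqCrude}
\|\wt g(t)\|_m\le C\eps^{3/4}.
\end{equation}
These solutions agree on overlaps, and their union embeds in $M$.

Let $y(t)$ be the $y$-coordinate of $\gamma$. As long as $t\le\mathsf t(y(t))$, the point $\gamma(t)$ lies on the axis of one of these tubes. So there is a first time $t_1$ with $t_1=\mathsf t(y(t_1))$. We call $y_1=y(t_1)$ the \emph{center} selected by $\gamma$. By \eqref{EqSpeed},
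\begin{equation}\label{EqCenter}
|y(t)-y_1|\le1.1\,e^{-t},\qquad0\le t\le t_1 .
\end{equation}
If $t_1<T_1$, then $(a+Ey_1)e^{t_1}=\pm\eta$, and we say that $\gamma$ \emph{exits with sign $\pm$}. Otherwise
\begin{equation}\label{EqStay}
|a+Ey_1|\le\eps^{1/(4A)}.
\end{equation}

\subsection{The iteration step}

\begin{prop}\label{PropStep}
Let $(S,p,\eps)$ be admissible, and let $|y_1|\le4$ satisfy \eqref{EqStay}. Put
\[
T=c\log\tfrac1\eps,\qquad\eps_+=\eps^{1+\kappa}.
\]
Translate $y_1$ to $0$. Then there are $p'=(a',b')$ with $|p'|\le C\|D-D(p)\|_{m'}$, and a map $\varphi$ which is $\cO(\eps^{3/4})$-close to the identity, such that the data $D_+$ of $\varphi^*g$ on $\{t=T,\ |x|\le9\}$ satisfy
\begin{equation}\label{EqStep}
\|D_+-D(p_+)\|_m\le\tfrac12\eps_+,\qquad\|D_+-D(p_+)\|_s\le\tfrac12\eps_+^{-K},
\end{equation}
where $p_+=(e^T(a+Ey_1+a'),\,b+b')$. Moreover $|a_+|\le\eps^{1/(8A)}$.

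Suppose that $D$ depends smoothly on $\sigma$, with $p,\eps,y_1$ fixed, and that $\|\pa_\sigma D\|_m\le\eps$ and $\|\pa_\sigma D\|_{s-1}\le\eps^{-K}$. Then $|\pa_\sigma p'|\le C\|\pa_\sigma D\|_{m'}$, and $\pa_\sigma(D_+-D(p_+))$ satisfies \eqref{EqStep} with $s-1$ in place of $s$.
\end{prop}

\begin{proof}
After the translation, $|a|\le\eps^{1/(4A)}$. Put $\nu=\eps^{1-\kappa/2}\le\eps^{1/(4A)}$. By \eqref{EqInterp} and Lemma~\ref{LemmaEnergy}, $\|\wt g(t)\|_{m'}\le C\nu e^{At}$ for $t\le T+2$.

Let $u$ solve $L_bu=0$ with the Cauchy data of $\wt g$. Since $g_p-g_b=\cO(|a|e^t)$, we have
\[
\|L_b\wt g(t)\|_{m+d}+\|B_b\wt g(t)\|_{m+d}\le C(|a|e^t+\nu e^{At})\nu e^{At}.
\]
Duhamel's formula gives
\[
\|(\wt g-u)(t)\|_{m+d+1}\le C\eps^{1/(4A)}\nu e^{2At},\qquad\|B_bu(5)\|_{m+d}\le C\eps^{1/(4A)}\nu .
\]
Take $p'$ and $\xi$ from Theorem~\ref{ThmLin}. By \eqref{EqConst}, $\eps^{1/(4A)}e^{2AT}=e^{-\beta_0T}=\eps^{2\kappa}$. Therefore
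\begin{equation}\label{EqRem}
\|(\wt g-g_b'(p')-\delta^*\xi)(t)\|_m\le C\nu\eps^{2\kappa},\qquad|t-T|\le2 .
\end{equation}

Let $\chi(t)$ vanish near $T-2$ and equal $1$ for $t\geq T-1$. Let $\varphi$ be the time one flow of $-\frac12\chi\xi^\sharp$, on $\{T-2\le t\le T+1,\ |x|\le9\}$. By \eqref{EqLin1}, it is within $C\nu e^{AT}\le C\eps^{3/4}$ of the identity in $C^{s+3}$. For $T\le t\le T+1$, Taylor's formula gives
\[
\varphi^*g-g_{p+p'}=\wt g-\delta^*\xi-g_b'(p')+\cO\bigl((|a|e^T+\nu e^{AT})\nu e^{AT}\bigr)
\]
in the norm $\|\cdot\|_m$. By \eqref{EqRem}, this is $\cO(\eps^{1+3\kappa/2})$, which proves the first bound.

For the second bound, note that $\varphi^*g$ solves \eqref{EqRed} with background $\varphi^*g_p$, and equals $g$ near $t=T-2$. Apply \eqref{EqEnergy} on $[0,T-2]$, and then on $[T-2,T]$ with this background. Since $\varphi^*g_p-g_{p+p'}$ is small in $C^{s+2}$, we get
\[
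\|D_+-D(p_+)\|_s\le Ce^{AT}\eps^{-K}=C\eps^{cA}\eps_+^{-K}.
\]
This proves \eqref{EqStep}. The bound on $a_+$ follows from $c\le1/(16A)$.

Now let $D$ depend on $\sigma$. By \eqref{EqInterp} and \eqref{EqEnergyDer}, $\|\pa_\sigma\wt g(t)\|_{m'}\le C\nu e^{At}$. The quantities $u$, $p'$, $\xi$ are linear in the Cauchy data of $\wt g$, through maps which do not depend on $\sigma$. So their $\sigma$-derivatives obey the same bounds, including \eqref{EqLin2}. Every error term above is at least quadratic in $(a,\wt g,p',\xi)$, and its derivative is bounded in the same way by the product rule. This gives the low norm bound. The high norm bound follows from \eqref{EqEnergyDer} with $j=s-1$ and $\varrho\le1$, on the same two time intervals.
\end{proof}

\subsection{Expansion and collapse}

For $a=\pm\eta$, the metric \eqref{EqKS} extends to the future until $r=\infty$, respectively $r=0$. Let $\varsigma=\int\eta\,|dr|/f$, starting at $t=0$, so that $|dy|\le d\varsigma$ on causal curves. The total range of $\varsigma$ is $1+\cO(\eta\log\frac1\eta)$, which we may assume is less than $2$. We call $\{|y|\le10-2\varsigma\}$ the \emph{lens}. Its lateral boundary is spacelike.

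For $a=-\eta$, the mean curvature of the slices $r=\mathrm{const}$ is $-\sqrt f\,(f'/2f+2/r)$, which tends to $-\infty$ as $r\to0$. Fix $r_1<\frac12$ at which it is at most $-3$, and put $\cK_1=r_1^{-6}$. In this case we end the lens at $r=r_1/2$.

\begin{lemma}\label{LemmaExit}
Data on $X$ which are sufficiently close to $D(\pm\eta,0)$ in $\|\cdot\|_m$ develop into a perturbed lens. Causal curves starting in $|x|\le2$ stay in it until they reach its future end. Moreover:
\begin{itemize}
\item[$(+)$] The future end is a smooth spacelike conformal boundary. We have $\cK\le2$ in the lens, and $\cK\to0$ at this boundary.
\item[$(-)$] The function $\cK$ increases strictly along causal curves and eventually exceeds $\cK_1$. The level set $\cK=\cK_1$ is spacelike, with mean curvature at most $-2$.
\end{itemize}
\end{lemma}

\begin{proof}
In case $(-)$ the lens is compact, and the model has $\cK=r^{-6}$ with $dr$ timelike. So the claim follows from Cauchy stability in $C^4$.

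In case $(+)$, $r^{-2}g_p$ extends smoothly through the spacelike hypersurface $r^{-1}=0$, and the closure of the lens in this extension is compact. Friedrich's conformal field equations \cite{Fr} (see also \cite{VK}) form a symmetric hyperbolic system which is regular at the conformal boundary. Hence Cauchy stability holds, on compact lens-shaped regions crossing that boundary, for the rescaled metric, the conformal factor and the rescaled Weyl tensor. This gives $(+)$, since $\cK$ is the sixth power of the conformal factor times the square of the rescaled Weyl tensor.

In both cases causal curves satisfy $|dy|\le\frac32d\varsigma$, and $2+\frac32\varsigma<10-2\varsigma$.
\end{proof}

If $\gamma$ exits, then \eqref{EqCrude} shows that the lemma applies to the slice $t=t_1$ of $\cT(y_1)$, once $\delta_0$ and $\eps_1$ are small.

\section{Final states}\label{SecProof}

\subsection{The three classes}

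Let $\gamma$ cross an admissible slab with $|p|\le\delta_0/2$. If $\gamma$ does not exit, apply Proposition~\ref{PropStep} at its center. By \eqref{EqCenter}, $\gamma$ meets the new slab in $|x|\le1.2$, and we repeat. This gives admissible triples $(S_n,p_n,\eps_n)$ with $\eps_n=\eps^{(1+\kappa)^n}$, together with centers $y_n$, times $T_n$ and corrections $p_n'$. Since $\sum_{n\ge1}\eps_n^{1-\kappa/2}\le2\eps$, there is a constant $C_1$ with
\begin{equation}\label{EqDelta}
\sum_n|p_n'|\le\delta:=C_1\bigl(\|D-D(p)\|_{m'}+\eps\bigr)\le2C_1\eps^{1-\kappa/2}.
\end{equation}
In particular $|p_n|\le\delta_0$ persists.

We say that $\gamma$ has class $(\pm)$ if it exits with sign $\pm$ at some stage, and class $(0)$ otherwise. The class does not depend on any choices. Indeed, along $\gamma$ we have $|\cK-1|\le\frac12$ in class $(0)$, we have $\cK\le2$ and $\cK\to0$ in class $(+)$, and $\cK$ exceeds $\cK_1>2$ in class $(-)$. By Lemma~\ref{LemmaExit}, the classes $(\pm)$ are open under locally uniform convergence of curves.

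In classes $(+)$ and $(0)$, the regions we construct contain the whole future part of $\gamma$. The reason is that late points of $\gamma$ in them are reached from the first slab by arbitrarily long timelike curves, on which $y$ and $\omega$ are constant. By global hyperbolicity, these points cannot converge in $M$.

\begin{prop}\label{PropChart}
A curve of class $(0)$ stays in an exterior region $F$ with parameters $b_\infty=\lim b_n$, $|b_\infty-b|\le\delta$, and \eqref{EqDecay} holds. If $E_\infty\ne0$, then the last assertion of Theorem~\ref{ThmMain} holds.
\end{prop}

\begin{proof}
Let $\hat a_n=a_n+E_ny_n$ be the parameter after centering. For $n\ge1$ we have $|y_n|\le2.3$. Let $\bar y_n$ be the bounded solution of $\bar y_n=e^{-T_n}(y_{n+1}+\bar y_{n+1})$. On the $n$-th centered tube, replace $x$ by $x-\bar y_ne^t$. For $t\le T_n+\frac1{10}$ this shift is at most $2.7$. So the new region $|x|\le4$ lies in the tube, and it contains $\gamma$.

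In the new coordinates, the parameter $a$ equals $\hat a_n+E_n\bar y_n$. Both $|a_{n+1}|$ and $|\hat a_{n+1}|$ are at most $\eps_n^{1/(8A)}$, hence $|E_{n+1}y_{n+1}|\le2\eps_n^{1/(8A)}$. Also $|\bar y_{n+1}|\le3\eps_n^c$. It follows that $e^{T_n}|\hat a_n+E_n\bar y_n|\le C\eps_n^c$. With \eqref{EqCrude}, the metric is therefore $g_{b_\infty}+\cO(\eps_n^c)$ in $C^{m-2}$ on the $n$-th piece.

We now patch the pieces. Near $S_{n+1}$ we have two charts: the $n$-th one composed with $\varphi$, and the $(n+1)$-st one. By the choice of $\bar y_n$ they agree on $S_{n+1}$. In both, the metric is $g_{b_\infty}+\cO(\eps_n^c)$. The transition map is determined by the normal exponential maps of $S_{n+1}$, so it is the identity plus $\cO(\eps_n^c)$ in $C^{m-4}$. Interpolating between the charts with a cutoff in $t$, on an interval of length $\frac1{10}$, gives a map $F\colon\Omega\to M$ with $F^*g-g_{b_\infty}=\cO(\eps_n^c)$ in $C^k$ on the $n$-th piece. On that piece $t\le C\log(1/\eps_n)$, which proves \eqref{EqDecay}. Since $(\Omega,F^*g)$ is a development of a part of the first slab, $F$ is an embedding.

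Let $E_\infty\ne0$. Then $y_n\to0$, so all the shifts tend to $0$. Suppose $\gamma'$ meets $x=\pm\frac32$ in the $n$-th piece, at time $t\le T_n+1$ of the $n$-th tube, with $n$ large. Traced backwards, $\gamma'$ crosses $S_n$. Up to time $t$ it has $|z|<\eta$, so its stopping time $t_1$ is later than $t$. By \eqref{EqCenter}, its center $y'$ satisfies $\pm(y'-y_n)e^t\ge\frac14$. Hence
\[
\pm\sgn(E_\infty)\,(a_n+E_ny')\ge C^{-1}|E_\infty|\eps_n^c-\eps_n^{1/(4A)}>\eps_n^{1/(4A)}.
\]
So \eqref{EqStay} fails, and $\gamma'$ exits with sign $\pm\sgn E_\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmMain}]
Take $s_0=s+10$. In the coordinates of \S\ref{SecKdS}, the slab $\{t=\tau_1,\ |x|\le9\}$ has width $\cO(e^{-\tau_1})$ in $\theta$. For a fixed large $\tau_1$ it is therefore embedded and acausal. Every causal curve crosses one of finitely many rotations of it in $\theta$. By Cauchy stability, these slabs are admissible with $p=0$, with $C\eps$ in place of $\eps$, and with $\delta\le C\eps$. So the statements on classes $(+)$ and $(0)$ follow from Lemma~\ref{LemmaExit} and Proposition~\ref{PropChart}.

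Put $\cC=J^+\bigl(\{\cK\ge\cK_1\}\cap J^+(\Sigma)\bigr)$. This set is closed by global hyperbolicity. A past-directed causal curve starting in one of our tubes or lenses stays in it down to its initial slice, and this slice lies in the preceding tube. Hence $\cC$ does not meet the tubes or the expanding lenses, and in a collapsing lens it equals $\{\cK\ge\cK_1\}$. In particular, exactly the curves of class $(-)$ meet $\cC$.

Let $q_0\in\pa\cC$, and take an inextendible timelike curve through $q_0$. It has class $(-)$, and $q_0$ is its first point in $\cC$. So $q_0$ lies in the interior of a collapsing lens. Thus $\pa\cC$ is a smooth spacelike hypersurface with mean curvature at most $-2$.

We conclude with Hawking's argument \cite[\S9.5]{Wa}. For $q_1\in\cC$, the set $\pa\cC\cap J^-(q_1)$ is compact. So the distance from $\pa\cC$ to $q_1$ is attained by a normal geodesic without focal points before $q_1$. Its expansion satisfies $\dot\vartheta\le1-\vartheta^2/3$ and $\vartheta(0)\le-2$. Hence its length is at most $\int_2^\infty(\vartheta^2/3-1)^{-1}d\vartheta<3$.
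\end{proof}

\subsection{Uniform stability}\label{SubsecSign}

\begin{lemma}\label{LemmaSign}
If the center $y_0$ selected by $\gamma$ satisfies $\pm(a+Ey_0)\ge2\delta+|E|/10$, then $\gamma$ has class $(\pm)$.
\end{lemma}

\begin{proof}
Suppose $\pm(a_n+E_ny_n)\ge2\delta+|E|/10$. If $\gamma$ exits at stage $n$, it does so with sign $\pm$. Otherwise $\pm a_{n+1}\ge e^{T_n}(\delta+|E|/10)$, while $|E_{n+1}y_{n+1}|\le4(|E|+\delta)$. So the inequality holds at stage $n+1$. It is incompatible with \eqref{EqStay} for large $n$.
\end{proof}

\begin{lemma}\label{LemmaBasin}
If an admissible triple with $|p|\le\delta_0/2$ has $|a|\le|E|/2$ and $\delta\le|E|/10$, then the development of its slab contains a subextremal exterior region with $|b_\infty-b|\le\delta$.
\end{lemma}

\begin{proof}
Consider the integral curves of a timelike vector field through the points $(x,\omega_0)$, $|x|\le2$. For $x=\pm2$ we have $\pm y_0\ge0.9$ by \eqref{EqCenter}. By Lemma~\ref{LemmaSign}, these two curves have classes $\pm\sgn E$. The classes $(\pm)$ are open and disjoint, so some intermediate curve has class $(0)$. Apply Proposition~\ref{PropChart}.
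\end{proof}

Theorem~\ref{ThmUniform} is the case $p=(0,b)$, $\delta\le2C_1\eps$. For sharpness, note that the data $D(|E|,0,J)$ are within $\cO(|E|)$ of $D(b)$. By Lemma~\ref{LemmaSign}, all curves crossing their slab have class $(+)$.

\subsection{Generic data}

Call a curve of class $(0)$ \emph{degenerate} if the iteration gives $E_\infty=0$ for every admissible slab, with $|p|\le\delta_0/2$, which it crosses. For each such slab, \eqref{EqDelta} and Lemma~\ref{LemmaSign} imply
\begin{equation}\label{EqDeg}
|E|\le\delta,\qquad|a|\le7\delta .
\end{equation}
Let $\mathcal G$ be the set of data without degenerate curves. We show that it has the properties stated in Theorem~\ref{ThmGeneric}.

\emph{Finiteness.} The inextendible causal curves from $\Sigma$ form a compact space under locally uniform convergence, and class $(0)$ is closed in it. Let $D\in\mathcal G$, and let $\gamma$ have class $(0)$, with subextremal exterior region $F$. The curves meeting $F(\{t>t_*,\ |x|<\frac32\})$ form a neighborhood of $\gamma$. By Proposition~\ref{PropChart}, those of class $(0)$ never leave this set. Finitely many such neighborhoods cover class $(0)$.

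\emph{Openness.} Suppose $D_j\to D\in\mathcal G$, and $\gamma_j$ is degenerate for $D_j$. By Cauchy stability, a subsequence of the $\gamma_j$ converges to a causal curve $\gamma$ for $D$. If $\gamma$ has class $(\pm)$, then so does $\gamma_j$ for large $j$, by Lemma~\ref{LemmaExit}. Otherwise $\gamma$ meets, in $|x|\le1.2$, a slab which satisfies \eqref{EqStep} and on which \eqref{EqDeg} fails. Then $\gamma_j$ crosses an admissible slab on which \eqref{EqDeg} fails. Both cases are impossible.

\emph{Density.} The operator $\Delta+1$ on $\Sigma$, with $\Delta$ the non-positive Laplacian, is invertible because $\ell\notin2\pi\Z$. It is the Jacobi operator of the slice $\tau=0$ of \eqref{EqNariai}. So the development of $D$ has a nearby maximal slice, with data $(\mathsf h,\mathsf k)$. Put
\[
\mathsf h_\sigma=\psi^4\mathsf h,\qquad\mathsf k_\sigma=\psi^{-2}\mathsf k+\tfrac\sigma3\mathsf h_\sigma .
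\]
These solve the constraints if $-8\Delta\psi+R_{\mathsf h}\psi=(2-\frac23\sigma^2)\psi^5+|\mathsf k|^2\psi^{-7}$. The linearization at $\sigma=0$, $\psi=1$ is close to $-8(\Delta+1)$, so there is a smooth family of solutions $\psi$ for small $\sigma$. The developments induce data on $\Sigma$ which tend to $D$ as $\sigma\to0$. It suffices to show that the set $\mathcal B$ of small $\sigma$ for which there is a degenerate curve has measure zero.

Let $\eps_n=\eps^{(1+\kappa)^n}$, $T_n=c\log(1/\eps_n)$ and $t_n=\sum_{j<n}T_j$. A \emph{branch} of generation $n$ is a smooth family of admissible triples $(S_\sigma,p,\eps_n)$, with data $D_\sigma$, indexed by an interval of $\sigma$. We require that $p$ be independent of $\sigma$, that $|a|+|E|\le\eps_n^{1/2}$, and that for some function $\lambda(\sigma)\ge\lambda_02^{-n}e^{t_n}$
\begin{equation}\label{EqCone}
\|\pa_\sigma D_\sigma\|_{m'}\le C_0\lambda,\qquad\|\pa_\sigma D_\sigma\|_{s-1}\le\eps_n^{-K-1}\lambda,\qquad\pa_\sigma a'\ge\lambda/2 .
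\end{equation}
Here $a'$ comes from Proposition~\ref{PropStep}, and the last condition is imposed for all $|y_1|\le4$. All these centers satisfy \eqref{EqStay}. The constants $\lambda_0$ and $C_0$ are fixed, with $C_0$ large.

For $D=D_N$, the variation in $\sigma$ at $\sigma=0$ has $\Phi=\frac23\sinh\tau=\frac13(e^t-e^{-t}(1-x^2))$. After centering at any $y_1$, its coefficient of $e^t$ is positive. By Theorem~\ref{ThmLin} and continuity, the finitely many initial slabs from the proof of Theorem~\ref{ThmMain} are therefore branches of generation $0$, if $\eps_0$ and $\sigma$ are small.

Given a branch of generation $n$, apply Proposition~\ref{PropStep} at each point $y_1$ of a grid of spacing $e^{-T_n}/10$ in $[-4,4]$. Every curve which crosses $S_\sigma$ crosses one of the resulting $\cO(e^{T_n})$ new slabs. Fix one of them. At each $\sigma$, apply the last part of the proposition to the derivative $(\eps_n/C_0\lambda)\pa_\sigma$, and use \eqref{EqInterp}. With $\lambda_+:=\pa_\sigma a_+\ge e^{T_n}\lambda/2$, this gives
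\begin{gather*}
|\pa_\sigma b_+|+\|\pa_\sigma D_+-\lambda_+(\pa_aD)(p_+)\|_{m'}\le Ce^{-T_n}\lambda_+,\\
\|\pa_\sigma D_+\|_{s-1}\le\eps_{n+1}^{-K-1}\lambda_+ .
\end{gather*}
The variation $\pa_aD(0)$ produces $a'=1$ at every center, by Theorem~\ref{ThmLin}. By continuity in $b$, the new family satisfies \eqref{EqCone} with $\lambda_+$.

By \eqref{EqDeg}, a degenerate curve can cross the new slab only if $|a_+|+|E_+|\le C\eps_{n+1}^{1-\kappa/2}$. Since $a_+$ is increasing in $\sigma$, these $\sigma$ are covered by $\cO(\eps_{n+1}^{-\kappa/2})$ intervals on each of which $p_+$ varies by at most $\eps_{n+1}/C$. Freezing $p_+$ on each interval gives, by \eqref{EqStep}, a branch of generation $n+1$. The length of its interval is at most $\eps_{n+1}/\inf\lambda_+$.

By induction, $\mathcal B$ is covered by the intervals of generation $n$, for every $n$. Their number is at most
\[
C^{n+1}e^{t_n}\prod_{j\le n}\eps_j^{-\kappa/2}\le C^{n+1}e^{t_n}\eps_n^{-(1+\kappa)/2},
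\]
and each has length at most $2^n\lambda_0^{-1}e^{-t_n}\eps_n$. The total length is $\cO((2C)^n\eps_n^{(1-\kappa)/2})$, which tends to $0$. This proves Theorem~\ref{ThmGeneric}.\qed

\subsection{Initial data producing many black holes}

We prove Theorem~\ref{ThmMany} by placing $N$ weak shells of gravitational waves around the circle. Increasing $N$, assume $\theta_N:=\ell/N<\pi$. Choose $\tau_1$ with $\int_{\tau_1}^\infty d\tau/\cosh\tau<\theta_N/16$. Let $\xi=\theta\cosh\tau_1$ be arclength on the slice $\tau=\tau_1$, and put $H=\tanh\tau_1$. The Nariai data there are
\[
\mathsf h_0=d\xi^2+\slg,\qquad\mathsf k_0=\tfrac H3\mathsf h_0+\mathsf s_0,\qquad\mathsf s_0=H(d\xi^2-\tfrac13\mathsf h_0).
\]

Let $\mathsf X=\slashed{\star}d\mathsf Y$, with $\mathsf Y$ of degree $2$, so that $\operatorname{div}\slashed\delta^*\mathsf X=-2\mathsf X$. Let $\chi\not\equiv0$ be smooth, even and $\theta_N$-periodic in $\theta$, and let it vanish on the \emph{gap} $|\theta|\le\theta_N/4$. Then
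\[
\mathsf s_1=2\chi\,d\xi\cdot\mathsf X+\tfrac12(\pa_\xi\chi)\,\slashed\delta^*\mathsf X
\]
is trace-free, divergence-free, and pointwise orthogonal to $\mathsf s_0$. For a constant $c_1$ and small $\mu>0$, put
\[
\mathsf s=(1+c_1\mu)\mathsf s_0+\sqrt\mu\,\mathsf s_1,\qquad\mathsf h=\psi^4\mathsf h_0,\qquad\mathsf k=\tfrac H3\mathsf h+\psi^{-2}\mathsf s .
\]
The constraints reduce to $-8\Delta\psi+2\psi=(2-\frac23H^2)\psi^5+|\mathsf s|^2\psi^{-7}$, which is smooth in $\mu$. Its linearization at $\mu=0$ is $-8(\Delta+\cosh^{-2}\tau_1)$, and this is invertible on $\theta_N$-periodic functions. So there is a solution $\psi=1+\mu\psi_1+\cO(\mu^2)$. The spherical mean $\bar\psi_1$ is even in $\theta$ and satisfies
\begin{equation}\label{EqShell}
(\pa_\theta^2+1)\bar\psi_1=-\tfrac18\cosh^2\tau_1\,\bigl(2c_1|\mathsf s_0|^2+\overline{|\mathsf s_1|^2}\bigr).
\end{equation}
As $\mu\to0$, these data induce data on $\Sigma$ which tend to $D_N$, by Cauchy stability.

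On the gap the data are smooth in $\mu$. Consider the $\mu$-derivative of the solution in the domain of dependence of the gap. By \eqref{EqDilaton} and evenness,
\[
\Phi=A_1\cosh\tau\cos\theta+B_1\sinh\tau,\qquad\Phi|_{\tau=\tau_1}=4\bar\psi_1 .
\]
By \eqref{EqShell}, $A_1$ is independent of $c_1$, and $B_1$ is a non-zero multiple of $c_1$. Moreover $A_1\ne0$. Otherwise, for $c_1=0$, $\bar\psi_1$ would vanish on the gaps. Integrating \eqref{EqShell} over $[0,\theta_N]$ against the positive function $\cos(\theta-\theta_N/2)$ would then give $\mathsf s_1=0$.

Let $\theta_0=\theta_N/8$, and choose $c_1$ so that $B_1=-A_1\cos\theta_0$. Use the coordinates of \S\ref{SecKdS} centered at $\theta_0$. By \eqref{EqCoord},
\[
\Phi=-A_1\sin\theta_0\,x+\cO(e^{-t}).
\]
Take a slab centered at $\theta_0$, at a fixed time so late that it lies in the domain of dependence of the gap. It is admissible with $p=0$ and $\eps=C\mu$. Apply Proposition~\ref{PropStep} with $y_1=0$. The last part of Theorem~\ref{ThmLin} gives
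\[
a_+=\cO(e^T\mu^2)=o(\mu),\qquad E_+=-\tfrac12A_1\mu\sin\theta_0+\cO(\mu^2).
\]
For the new slab, \eqref{EqDelta} gives $\delta=\cO(\mu^{(1+\kappa)(1-\kappa/2)})=o(\mu)$. So for small $\mu$, Lemma~\ref{LemmaBasin} yields a subextremal exterior region in the domain of dependence of the gap. The $N$ gaps have disjoint domains of dependence. The hypotheses of Lemma~\ref{LemmaBasin} hold with strict inequalities, so they persist under small perturbations of the data on $\Sigma$. This proves Theorem~\ref{ThmMany}.\qed

\end{document}
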